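\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\git}{/\!\!/}

\title[Exotic compactifications of spaces of hypersurfaces]{A classification of the spaces of hypersurfaces admitting exotic modular compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

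\begin{document}

\begin{abstract}
We determine the degrees and dimensions in which GIT semistability is the only open condition on projective hypersurfaces with a proper good moduli space. For forms of degree $d\geq 3$ in $N\geq 3$ variables, this happens exactly when $N$ divides $d$ and in five sporadic cases: plane quartics, sextic surfaces, and cubics of dimension two, three and four. In every other case we construct a new proper moduli space of hypersurfaces, which is not a scheme. When $d$ is large and not divisible by $N$, at least exponentially many of these spaces contain unstable hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

Smooth hypersurfaces of degree $d$ in $\PP^{N-1}$ have an affine moduli space, and the standard way to complete it is to allow all semistable hypersurfaces \cite{MFK}. There is only one linearization up to scale, so geometric invariant theory offers no second choice. In this paper we decide, for every $N\geq3$ and $d\geq3$, whether a second choice nevertheless exists.

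We work over $\C$. Let $V$ be the space of forms of degree $d$ in $x_1,\ldots,x_N$, let $G=\GL_N$, and let $V^{ss}\subset V$ be the set of forms that are semistable for $\SL_N$.

\begin{definition}
A \emph{modular compactification} is a nonempty $G$-invariant open set $U\subseteq V-\{0\}$ such that $[U/G]$ has a proper good moduli space $U\git G$. It is \emph{exotic} if $U\neq V^{ss}$.
\end{definition}

Equivalently, it is a nonempty open substack of the stack $[\PP(V)/\mathrm{PGL}_N]$ of all hypersurfaces that has a proper good moduli space. We will see that it automatically contains every smooth hypersurface (Proposition \ref{prop:smooth}). Our main result is the following.

\begin{theorem}\label{thm:main}
Let $N\geq 3$ and $d\geq 3$. Then $V^{ss}$ is the only modular compactification if and only if $N$ divides $d$ or
\[
(N,d)\in\{(3,4),\ (4,6),\ (4,3),\ (5,3),\ (6,3)\}.
\]
\end{theorem}

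For instance, Calabi--Yau hypersurfaces have a unique compactification in every dimension, while plane quintics, quintic surfaces, quartic threefolds and cubic fivefolds do not.

To describe the new spaces we need some notation. Let $A\subset\Z^N$ be the set of exponents of monomials of degree $d$, and let $b=(d/N,\ldots,d/N)$. A \emph{weight} is a vector $f\in\Q^N$, regarded as the function $f(a)=\sum f_ia_i$. We write $V_{f\geq0}$, $V_{f=0}$, etc.\ for the spans of the corresponding monomials, and $F_f$ for the component of $F\in V$ in $V_{f=0}$.

\begin{definition}
Let $\lambda$ be a weight with distinct entries such that $A_\lambda=\{a\in A:\lambda(a)=0\}$ consists of $N-1$ linearly independent vectors. Let $\sigma_\lambda$ be the relative interior of the simplex $\conv(A_\lambda)$. We call $\lambda$
\begin{enumerate}
\item a \emph{balanced wall} if $b\in\sigma_\lambda$;
\item a \emph{flipping wall} if $\lambda(b)<0$ and $b$ is in the relative interior of $\conv(A_\lambda\cup\{a\})$ for every $a\in A$ with $\lambda(a)<0$.
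\end{enumerate}
Walls are taken up to positive scaling. A set $\Lambda$ of walls is \emph{admissible} if it is $S_N$-invariant and any $\lambda,\mu\in\Lambda$ satisfy $\sigma_\lambda\cap\sigma_\mu\neq\emptyset$ and $\mu\neq-\lambda$.
\end{definition}

\begin{definition}
Let $V_\lambda^\circ\subset V_{\lambda\geq0}$ consist of the forms in which every monomial of $A_\lambda$ appears. For $\Lambda$ admissible, the set of \emph{$\Lambda$-semistable forms} is
\[
U_\Lambda=\Big(V^{ss}\cup\bigcup_{\lambda\in\Lambda}GV_\lambda^\circ\Big)-\bigcup_{\lambda\in\Lambda}GV_{\lambda\leq0}.
\]
\end{definition}

\begin{theorem}[= Theorem \ref{thm:construction}]
For every nonempty admissible set $\Lambda$, the set $U_\Lambda$ is an exotic modular compactification. It contains unstable forms if $\Lambda$ contains a flipping wall.
\end{theorem}

The moduli space of an exotic compactification is never a scheme (Proposition \ref{prop:scheme}). Even so, these spaces are abundant.

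\begin{theorem}[= Theorem \ref{thm:count}]
For each $N\geq3$ there is a $c>0$ with the following property. If $d$ is large and $N\nmid d$, then at least $2^{\,c\,d^{(N-1)(N-2)/2}}$ modular compactifications contain unstable forms.
\end{theorem}

The problem of finding all open sets with a complete quotient was studied by Bia{\l}ynicki-Birula and Sommese for $\C^*$ and $\SL_2$ \cite{BS}. For tori acting on smooth varieties it was solved by Heinloth and Zhang \cite{HZ}. For linear actions on projective space, Bia{\l}ynicki-Birula and \'Swi\c{e}cicka reduced the description of good quotients to the maximal torus and gave examples that are not quasi-projective \cite{BSw}. The number of open sets with a complete quotient is always finite \cite{BB,Zh}. Among specific moduli problems, the question of uniqueness was raised for bundles on a curve by Weissmann and Zhang \cite{WZ}, and Fernandez Herrero, Weissmann and Zhang showed that there are no exotic compactifications there \cite{FWZ}. Pointed Gorenstein curves of genus one, on the other hand, have many non-projective compactifications \cite{BDP}. To our knowledge the question had not been answered for hypersurfaces. We answer it in all cases, though we do not list every compactification when there is more than one.

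The existence half of Theorem \ref{thm:main} occupies Sections \ref{sec:construction} and \ref{sec:walls}, and the uniqueness half occupies Section \ref{sec:classification}. There we force particular forms into an arbitrary compactification as limits of test families. This technique is used for curves in \cite[Section 6]{BKN}, and Luna's stratification plays a similar role in \cite{FWZ}.

\section{Examples}\label{sec:examples}

The flipping condition can be tested with linear functions. If $A_\lambda=\{m_1,\ldots,m_{N-1}\}$ and $\lambda(b)<0$, write
\[
a-b=\sum_j k_j(a)(m_j-b)\qquad(a\in A).
\]
The condition says that every $k_j(a)$ is negative whenever $\lambda(a)<0$. We show in Lemma \ref{lem:cross} that an $S_N$-invariant set of flipping walls is admissible as soon as any two of them are negative at a common point of $A$.

\begin{example}\label{ex:quintic}
For plane quintics take $\lambda=\frac15(8,3,-12)$, so that $\lambda(a)=4a_1+3a_2-12$ on $A$. Then $A_\lambda=\{x_1^3x_3^2,\ x_2^4x_3\}$ and
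\[
k_1=7a_1+5a_2-20,\qquad k_2=5a_1+4a_2-15.
\]
The maximal pairs $(a_1,a_2)$ with $\lambda(a)<0$ are $(2,1)$, $(1,2)$, $(0,3)$, and $k_1,k_2$ are negative at each. So $\lambda$ is a flipping wall. Any two permutations of $\lambda$ are negative on a monomial $x_i^2x_j^2x_k$ with exponent $2$ at the positions of their negative entries. Hence $\Lambda=S_3\lambda$ is admissible.

We obtain $U_\Lambda$ from $V^{ss}$ by adding the quintics with an $E_6$ singularity and then discarding the closure of the set of unions of a quartic and a hyperflex line.
\end{example}

\begin{example}\label{ex:septic}
For plane septics take $\lambda=\frac17(16,-5,-12)$, so that $\lambda(a)=4a_1+a_2-12$. Then $A_\lambda=\{x_1^3x_3^4,\ x_1^2x_2^4x_3\}$ and
\[
k_1=5a_1+a_2-14,\qquad k_2=7a_1+2a_2-21.
\]
These are negative at the maximal pairs $(2,3)$, $(1,6)$, $(0,7)$ with $\lambda(a)<0$. Any two permutations of $\lambda$ are negative on a common $x_i^7$. So $S_3\lambda$ is an admissible set of flipping walls.
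\end{example}

\begin{example}
For quintic surfaces, $\lambda=(-4,1,5,-2)$ is a balanced wall, with
\[
A_\lambda=\{x_1^2x_3^2x_4,\ x_2x_3x_4^3,\ x_1x_2^4\}.
\]
For $\Lambda=S_4\lambda$ we get the proper subset $U_\Lambda=V^{ss}-GV_{\lambda\leq0}$ of $V^{ss}$.
\end{example}

\section{Preliminaries}

\subsection{Weights}
An integral weight $f$ defines the one-parameter subgroup $f(t):x_i\mapsto t^{f_i}x_i$, and $F_f=\lim_{t\to0}f(t)F$ for $F\in V_{f\geq0}$. The subspace $V_{f\geq0}$ is preserved by a Borel subgroup containing the diagonal torus, so $GV_{f\geq0}$ is closed. By the Hilbert--Mumford criterion, $F$ is semistable if and only if $F\in GV_{f\geq0}$ implies $f(b)\geq0$. In particular the Newton polytope of a semistable form contains $b$. A form is \emph{polystable} if it is nonzero and its $\SL_N$-orbit is closed.

If $\lambda$ has distinct entries, let $H_\lambda$ be the maximal unipotent group of substitutions $x_i\mapsto x_i+\sum_{\lambda_j>\lambda_i}c_{ij}x_j$. It preserves $V_{\lambda\geq0}$ and does not change $F_\lambda$ for $F\in V_{\lambda\geq0}$.

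\begin{lemma}\label{lem:bruhat}
If $\lambda$ has distinct entries and $F\in V_{\lambda\geq0}\cap GV_{f\geq0}$, then $uF\in V_{wf\geq0}$ for some $u\in H_\lambda$ and $w\in S_N$. In particular $F_\lambda\in V_{wf\geq0}$.
\end{lemma}
\begin{proof}
Let $B$ be a Borel subgroup as above preserving $V_{f\geq0}$, and use the Bruhat decomposition $G=H_\lambda S_NB$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Suppose $f_1\geq\cdots\geq f_N$, and set $f_i^*=f_{N+1-i}$. If $V_{f\geq0}$ contains a smooth form, then $f_i+f_i^*\geq0$ for all $i$, with equality only if $f_i=f_i^*=0$.
\end{lemma}
\begin{proof}
The first $N-i$ partial derivatives of the form have a common zero on the linear space $x_1=\cdots=x_{i-1}=0$. So some later partial derivative is not identically zero there, which gives $f_i^*+(d-1)f_i\geq0$. Likewise $f_i+(d-1)f_i^*\geq0$. Add the two inequalities, and use $d\geq3$ for the case of equality.
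\end{proof}

\subsection{Good moduli spaces}
For a discrete valuation ring $R$ with uniformizer $\pi$, let $\Theta_R=[\operatorname{Spec}R[s]/\mathbb{G}_m]$ and $\overline{ST}_R=[\operatorname{Spec}(R[s,t]/(st-\pi))/\mathbb{G}_m]$, where $s$ and $t$ have opposite weights $\pm1$. Each has a closed point $0$. A stack is \emph{$\Theta$-reductive}, respectively \emph{S-complete}, if maps to it from $\Theta_R-0$, respectively $\overline{ST}_R-0$, extend uniquely over $0$.

\begin{theorem}[{\cite[Theorem A]{AHH}}]\label{thm:AHH}
A stack of finite type over $\C$ with affine diagonal has a separated good moduli space if and only if it is $\Theta$-reductive and S-complete. This space is proper if and only if the stack satisfies the existence part of the valuative criterion.
\end{theorem}

\begin{definition}
Let $U\subseteq V$ be open and $G$-invariant. A weight $f$ is a \emph{tie} for $U$ if $U$ meets both $V_{f\geq0}$ and $V_{f\leq0}$.
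\end{definition}

\begin{proposition}\label{prop:tie}
The stack $[U/G]$ has a separated good moduli space if and only if $F_f\in U$ for every tie $f$ and every $F\in U\cap V_{f\geq0}$.
\end{proposition}
\begin{proof}
The stack $[V/G]$ is $\Theta$-reductive and S-complete. So the maps in question extend uniquely to $[V/G]$, and the only issue is whether $0$ lands in $U$. Vector bundles on $\Theta_R$ and $\overline{ST}_R$ are sums of characters of $\mathbb{G}_m$. An extension is therefore given by an integral weight $f$ and an equivariant map to $V$.

For $\Theta_R$ this is an $R$-point $F$ of $V_{f\geq0}$. The complement of $0$ lands in $U$ when the special fiber of $F$ and the generic fiber of $F_f$ lie in $U$, and $0$ goes to the special fiber of $F_f$. For $\overline{ST}_R$, the two axes give forms $F\in V_{f\geq0}$ and $F'\in V_{f\leq0}$ with $F_f=F'_f$, and every such pair occurs. The complement of $0$ lands in $U$ when $F,F'\in U$, and $0$ goes to $F_f$. In both cases $f$ is a tie, so the condition is sufficient.

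Conversely, let $f$ be a tie. The images of $U\cap V_{f\geq0}$ and $U\cap V_{f\leq0}$ in $V_{f=0}$ are nonempty and open, so they meet. By S-completeness $U$ meets $V_{f=0}$. Given $F\in U\cap V_{f\geq0}$, apply $\Theta$-reductivity to a general line through $F$ in $V_{f\geq0}$.
\end{proof}

The next argument is Mumford's \cite[Converse 1.13]{MFK}.

\begin{proposition}\label{prop:scheme}
If $U$ is a modular compactification and $U\git G$ is a scheme, then $U=V^{ss}$.
\end{proposition}
\begin{proof}
The preimage of an affine open subset of $U\git G$ is an invariant affine open subset of $V-\{0\}$. It is therefore the nonvanishing locus of a homogeneous $\SL_N$-invariant of positive degree. So $U$ is the preimage of an open subset of $V^{ss}\git G$, and this subset is everything because it is proper.
\end{proof}

\subsection{Fixed loci}

\begin{theorem}[Luna \cite{Lu}]\label{thm:luna}
Let a reductive group $H$ act on an affine variety $Y$, and let $\Gamma\subseteq H$ be a reductive subgroup with centralizer $Z$. Then $Y^\Gamma\git Z\to Y\git H$ is finite. For $y\in Y^\Gamma$, the orbit $Hy$ is closed if and only if $Zy$ is closed.
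\end{theorem}

We call the second statement \emph{Luna's criterion}. For example, suppose $F$ is fixed by a weight with distinct entries and $b$ is in the relative interior of its Newton polytope. Then $F$ is polystable.

\section{Construction of the $\Lambda$-semistable moduli spaces}\label{sec:construction}

\begin{lemma}\label{lem:cross}
Let $\lambda$ be a wall.
\begin{enumerate}
\item The Newton polytope of every semistable form meets $\sigma_\lambda$. In particular, every monomial of $A_\lambda$ appears in every semistable form in $V_{\lambda\leq0}$.
\item If $\lambda$ and $\lambda'$ are flipping walls that are negative at a common point of $A$, then $\sigma_\lambda$ meets $\sigma_{\lambda'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear for balanced walls, so let $\lambda$ be flipping. Place the origin at $b$ and scale so that $\lambda=\ell-1$ with $\ell$ linear. Let $C$ be the open cone spanned by $A_\lambda$. Then $\sigma_\lambda=C\cap\{\ell=1\}$, and the points of $A$ with $\lambda<0$ lie in $-C$.

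For (1), write $0$ as a convex combination of monomials of the form. Some terms have $\lambda<0$, and their sum lies in $-C$. So the weighted average $p$ of the remaining terms lies in $C$, and $\ell(p)\geq1$. The segment $[0,p]$ meets $\sigma_\lambda$.

For (2), define $\ell'$ and $C'$ in the same way, and assume $A_\lambda\neq A_{\lambda'}$. By hypothesis there is a point $p\in C\cap C'$. Write it as a positive combination of $A_{\lambda'}$ and delete the terms with $\lambda<0$. The result $p^+$ lies in $C\cap\overline{C'}$ and satisfies $\ell(p^+)\geq\ell'(p^+)$. Equality would put $p^+$ in the span of $A_\lambda\cap A_{\lambda'}$, which misses $C$. So $\ell>\ell'$ somewhere on $C\cap C'$, and by symmetry $\ell<\ell'$ somewhere on $C\cap C'$. This convex cone therefore has a point with $\ell=\ell'=1$.
\end{proof}

\begin{lemma}\label{lem:tests}
Let $\Lambda$ be admissible and $\lambda\in\Lambda$.
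\begin{enumerate}
\item If $f\geq0$ on $A_\lambda$ and $f\leq0$ at a point of $\sigma_\lambda$, then $f$ is a multiple of $\lambda$.
\item If $\mu\in\Lambda$ and either $\mu\geq0$ or $\mu\leq0$ on $A_\lambda$, then $\mu=\lambda$.
\item If $V_{f\geq0}$ meets $GV_\lambda^\circ$ or $V^{ss}\cap GV_{\lambda\leq0}$, then $f\geq0$ on $A_\mu$ for some $\mu\in S_N\lambda$.
\item A form $F\in V_\lambda^\circ$ lies in $U_\Lambda$ unless $F\in H_\lambda F_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $f$ must vanish on $A_\lambda$. Part (2) follows from (1) and admissibility. Part (3) follows from Lemma \ref{lem:bruhat}, applied to $\lambda$ or $-\lambda$, and Lemma \ref{lem:cross}(1). For (4), suppose $F\in GV_{\mu\leq0}$ with $\mu\in\Lambda$. Lemma \ref{lem:bruhat} gives $uF\in V_{\lambda\geq0}\cap V_{w\mu\leq0}$. Then $w\mu=\lambda$ by (2), so $uF=F_\lambda$.
\end{proof}

\begin{theorem}\label{thm:construction}
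For every nonempty admissible set $\Lambda$, the set $U_\Lambda$ is an exotic modular compactification. It meets $V_\lambda^\circ$ for each $\lambda\in\Lambda$, so it contains unstable forms if $\Lambda$ contains a flipping wall.
\end{theorem}
\begin{proof}
\emph{Openness.} It suffices to show that the complement of $V^{ss}\cup\bigcup GV_\lambda^\circ$ is closed. We claim it is the union of the finitely many sets $GV_{f\geq0}$ such that $f(b)<0$ and $f$ takes a negative value on every $A_\mu$, $\mu\in\Lambda$. These sets lie in the complement by Lemma \ref{lem:tests}(3).

Conversely, let $F$ be in the complement. We may assume $F\in V_{f\geq0}$ with $f(b)<0$, and we are done unless $f\geq0$ on some $A_\lambda$. In that case $\lambda$ is flipping, and $f(a)<0$ whenever $\lambda(a)<0$. So $F\in V_{\lambda\geq0}$, and $F$ omits some $m\in A_\lambda$. Perturb $\lambda$ slightly to a weight $f'$ that is negative at $m$ and zero on $A_\lambda-\{m\}$. Then $F\in V_{f'\geq0}$, and $f'$ has the required properties by Lemma \ref{lem:tests}(2).

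\emph{Smooth forms lie in $U_\Lambda$.} They are semistable by Lemma \ref{lem:smooth}. Suppose one lies in $V_{\lambda\leq0}$, and order the variables so that $f=-\lambda$ is decreasing. By the same lemma, the entries of $f+f^*$ are nonnegative and at most one is zero. So $f+f^*$ can vanish on $\conv(A)$ only at a vertex. But it vanishes on $\sigma_\lambda\cap\sigma_{\lambda^*}\neq\emptyset$, a contradiction.

\emph{Separatedness.} Let $f\neq0$ be a tie. We claim that $f$ takes a negative value on every $A_\lambda$. Suppose instead that $f\geq0$ on $A_\lambda$, and choose $F'\in U_\Lambda\cap V_{f\leq0}$. If $F'$ is semistable, its Newton polytope meets $\sigma_\lambda$. If not, then $f\leq0$ on some $A_\mu$ by Lemma \ref{lem:tests}(3), and $\sigma_\mu$ meets $\sigma_\lambda$. Either way $f$ is a multiple of $\lambda$ by Lemma \ref{lem:tests}(1). Then $U_\Lambda$ meets $V_{\lambda\leq0}$, which is absurd.

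The claim also applies to $-f$. By Lemma \ref{lem:tests}(3), all forms of $U_\Lambda$ in $V_{f\geq0}$ or $V_{f\leq0}$ are semistable, so $f(b)=0$. For $F\in U_\Lambda\cap V_{f\geq0}$ the limit $F_f$ is therefore semistable. It lies in no $GV_{\lambda\leq0}$, again by Lemma \ref{lem:tests}(3). Proposition \ref{prop:tie} now gives a separated good moduli space.

\emph{Existence of limits.} By density, it suffices to find a limit in $U_\Lambda$ for a smooth form $F$ over $\C((\pi))$, allowing finite base change and changes of coordinates. We use an elementary modification in the style of Langton, as in \cite[Section 6]{AHH}.

Start with a semistable limit $F(0)$. If it is not in $U_\Lambda$, we may assume that $F(0)\in V_{\lambda\leq0}$. Then $Z=F(0)_\lambda$ lies in $V_\lambda^\circ$ by Lemma \ref{lem:cross}(1). After applying $\lambda(\pi^{-\epsilon})$ for a small rational $\epsilon>0$, we have $F(0)=Z$. Choose a $\lambda$-graded complement $W$ to the tangent space of $H_\lambda Z$ in $V_{\lambda>0}$. The map
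\[
H_\lambda\times(V_{\lambda\leq0}\oplus W)\longrightarrow V
\]
is smooth at $(1,Z)$. By Hensel's lemma we may assume that $F$ lies in $V_{\lambda\leq0}\oplus W$, still with $F(0)=Z$. Its $W$-component is nonzero because its generic fiber is smooth. Now apply $\lambda(\pi^{-s})$ for the largest $s$ that keeps $F$ integral. The new limit is $Z+Y$ with $0\neq Y\in W$.

The point $Z$ is isolated in $H_\lambda Z\cap(Z+W)$, and $\lambda(t)$ preserves this set and contracts it to $Z$. So the set is $\{Z\}$, and $Z+Y\in U_\Lambda$ by Lemma \ref{lem:tests}(4).

Finally, applying this modification to a smoothing of any $Z\in V_\lambda^\circ\cap V_{\lambda=0}$ shows that $U_\Lambda$ meets $V_\lambda^\circ$. If $\lambda$ is flipping, these forms are unstable. If $\lambda$ is balanced, then $Z$ is polystable and $Z\notin U_\Lambda$. In both cases $U_\Lambda\neq V^{ss}$.
\end{proof}

\section{Existence of walls}\label{sec:walls}

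Throughout this section $N\nmid d$. We verify that the entries of a weight are distinct by the following observation.

\begin{lemma}\label{lem:distinct}
Suppose $A_\lambda$ is linearly independent, and any two variables have total degree at least $2$ in some monomial of $A_\lambda$. Then the entries of $\lambda$ are distinct.
\end{lemma}
\begin{proof}
If $\lambda_i=\lambda_j$, redistributing the exponents of $x_i$ and $x_j$ gives three collinear points of $A_\lambda$.
\end{proof}

Our balanced walls come from lists of monomials with
\begin{equation}\label{eq:balance}
2m_0+m_1+\cdots+m_{N-2}=(d,\ldots,d)
\end{equation}
that visibly satisfy the degree condition of Lemma \ref{lem:distinct}. For each list we check that the weights vanishing on it are the multiples of a single $\lambda$, that $A_\lambda$ has no other elements, and that $-\lambda\notin S_N\lambda$. Then $S_N\lambda$ is an admissible set of balanced walls. Note that a permutation carrying $\lambda$ to $-\lambda$ would preserve $A_\lambda$, and would fix $m_0$ by \eqref{eq:balance}.

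\begin{proposition}\label{prop:general}
Suppose $N\geq4$ and $d\geq4$, and exclude the case $N=4$, $d\equiv2\pmod4$. Then there is a nonempty admissible set of balanced walls.
\end{proposition}
\begin{proof}
Put $D=d-1$. Next to each monomial below we name its coefficient in a rational combination of the list. We will show that such a combination lies in $A$ only if it is a single monomial of the list. All congruences between coefficients are modulo $\Z$.

\emph{The list for $d=2h$.} Use variables $x,y,t_0,\ldots,t_l$ with $l=N-3$, and take
\[
m_0=x^hy^{h-1}t_0\ \ (\alpha),\qquad y^2t_0^{d-3}t_l\ \ (\beta),\qquad t_{i-1}t_i^D\ \ (\gamma_i),\quad 1\leq i\leq l.
\]
With $\gamma_{l+1}=\beta$, the exponents of the combination are
\[
h\alpha,\qquad (h-1)\alpha+2\beta,\qquad \alpha+(d-3)\beta+\gamma_1,\qquad D\gamma_i+\gamma_{i+1}.
\]
If these are integers, we find in turn $\alpha\equiv2\beta$, $d\beta\equiv0$, and $\gamma_i\equiv\beta$ for all $i$.

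\emph{The list for $d=2h+1$.} Write $N-3=k+l$ with $k-l\in\{1,2\}$. Use variables $s_0,\ldots,s_k,t_0,\ldots,t_l,z$, and take
\[
m_0=s_0^ht_0^hz\ \ (\alpha),\qquad s_kt_lz^{d-2}\ \ (\beta),\qquad s_{i-1}s_i^D\ \ (\gamma_i),\qquad t_{j-1}t_j^D\ \ (\gamma'_j)
\]
for $1\leq i\leq k$ and $1\leq j\leq l$. With $\gamma_{k+1}=\gamma'_{l+1}=\beta$, the exponents are
\[
h\alpha+\gamma_1,\quad h\alpha+\gamma_1',\quad \alpha+(D-1)\beta,\quad D\gamma_i+\gamma_{i+1},\quad D\gamma'_j+\gamma'_{j+1}.
\]
If these are integers, then $\gamma_1\equiv\gamma_1'\equiv h(D-1)\beta$ and $\beta\equiv(-D)^k\gamma_1\equiv(-D)^l\gamma_1$. Hence $(D^2-1)\beta\equiv0$, and so $d\gamma_1\equiv0$. It follows again that all $\gamma_i$ and $\gamma'_j$ are congruent to $\beta$, that $d\beta\equiv0$, and that $\alpha\equiv2\beta$.

\emph{Grouping the coefficients.} Suppose the combination lies in $A$, so that the coefficients sum to $1$. Then $N\beta\equiv0$, so all coefficients lie in $\frac1g\Z$ with $g=\gcd(N,d)\leq N/2$. Because the exponents are nonnegative, each negative coefficient is outweighed by others. We group them as follows.
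\begin{enumerate}
\item A negative $\gamma_i$ or $\gamma'_j$ is grouped with its successor. The sum is at least $D-1$ times its absolute value. If $\gamma_k$ and $\gamma'_l$ are both negative, they form a triple with $\beta$, whose sum is at least $(D-2)|\gamma_k|$.
\item A negative $\beta$ is grouped with $\alpha$, and also with $\gamma_1$ if $d\geq6$ is even and $\gamma_1>0$. The sum is at least $2|\beta|$ if $d\geq5$, and at least $|\beta|$ if $d=4$.
\item A negative $\alpha$, which requires $d$ odd, is grouped with $\gamma_1$. The sum is at least $(h-1)|\alpha|$.
\end{enumerate}
These groups are disjoint. Each remaining coefficient is nonnegative and forms a group by itself.

Suppose $\beta\notin\Z$. The $N-2$ coefficients other than $\alpha$ have absolute value at least $1/g$, and so does $\alpha$ if $d$ is odd. A group containing $r$ of these $N-2$ coefficients has sum at least $r/g$, except that the triple may fall short by $1/g$ when $d=5$. For $d\neq5$ we get $N-2\leq g\leq N/2$, so $N=4$ and $g=2$, which is the excluded case. For $d=5$ we get $g=5$ and $N-3\leq5$, contradicting $N\geq2g$.

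So the coefficients are integers. A group with a negative member now has sum at least $2$, except in (2) with $d=4$ and in (3) with $d=5$. In those two cases its sum is at least $1$, and another group has positive sum, namely the group of $\gamma_l$, respectively $\gamma'_1$. The total is $1$, so no coefficient is negative, and the combination is a single monomial of the list.

\emph{Independence and asymmetry.} For $d$ even, a weight $\lambda$ vanishing on the list is determined by $\lambda(t_l)$, which we take to be $1$. A permutation carrying $\lambda$ to $-\lambda$ must fix $x$, the only variable that occurs in just one monomial. This forces $\lambda(x)=0$, that is, $(h-1)((d-3)s+1)=2s$ with $s=(-D)^l$. But $s$ does not divide $h-1$.

For $d$ odd, a weight vanishing on the list and on $z$ has $\lambda(s_0)=-\lambda(t_0)$ and $\lambda(s_k)=-\lambda(t_l)$. Since $k\neq l$, it is zero. So $\lambda$ is unique up to scale and $\lambda(z)\neq0$. A permutation fixing $m_0$ fixes $z$, so it cannot carry $\lambda$ to $-\lambda$.
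\end{proof}

\begin{proposition}\label{prop:plane}
If $N=3$ and $d\geq8$, there is a nonempty admissible set of balanced walls.
\end{proposition}
\begin{proof}
For $d=2h$ take $m_0=(h,h-1,1)$ and $m_1=(0,2,d-2)$. For $d=2h+1\geq11$ take $m_0=(h,h-1,2)$ and $m_1=(1,3,d-4)$. The vector $m_0-m_1$ is primitive because $3\nmid d$. Both $2m_0-m_1$ and $2m_1-m_0$ have a negative entry. So $A_\lambda=\{m_0,m_1\}$. Only the identity permutation fixes $m_0$.
\end{proof}

\begin{proposition}\label{prop:cubic}
If $d=3$ and $N\geq7$, there is a nonempty admissible set of balanced walls.
\end{proposition}
\begin{proof}
First let $N\neq9$. Put $k=N-4$ and $J=J_k=((-2)^k-1)/3$, an odd integer with $|J|\geq3$. Take
\[
\lambda=(1,-2,4,\ldots,(-2)^k,\ J,\ -2J,\ -1-J),
\]
and call the last three entries special. The elements of $A_\lambda$ are the triples of entries with sum zero. Our list consists of
\[
m_0=((-2)^k,-2J,-1-J),\quad (1,J,-1-J),\quad (J,J,-2J),
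\]
and $((-2)^{i},(-2)^{i},(-2)^{i+1})$ for $0\leq i<k$. It satisfies \eqref{eq:balance}, and it determines $\lambda$ from its first entry. We check that there are no other triples, according to the number of special entries.

With none, the two entries of smallest absolute value must agree, and the triple is on the list. With one, note that a sum of two powers of $-2$ has exactly two nonzero digits in base $-2$. But $-J$ and $2J$ have $k\geq3$ nonzero digits, while $1+J$ has $(k-1)/2$ for $k$ odd and $k/2+1$ for $k$ even, and $k\neq5$. With two, the third entry would be $1$, $(-2)^k$, $J$, $-2J$, $4J$ or $-4J_{k-1}$, and only the first two are powers of $-2$. With three, reduction modulo $J$ leaves only $(J,J,-2J)$. Finally, $(-2)^k$ is the only entry of maximal absolute value, so $-\lambda\notin S_N\lambda$.

For $N=9$, append $0$ to the weight $(1,-2,4,-8,16,5,-10,-6)$ found for $N=8$. No two of these eight entries are opposite, so the only new monomial is $x_9^3$.
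\end{proof}

For the remaining surfaces we use flipping walls.

\begin{proposition}\label{prop:surface}
If $N=4$ and $d=4q-2$ with $q\geq3$, there is a nonempty admissible set of flipping walls.
\end{proposition}
\begin{proof}
Take
\begin{gather*}
m_1=(q,3q-2,0,0),\quad m_2=(q+1,q-3,2q,0),\quad m_3=(q-2,q-1,1,2q),\\
\lambda=(6q^3-4q^2,\ -2q^3,\ -2q^3-4q^2+2q,\ -2q^3+8q^2-2q-1).
\end{gather*}
Then $\lambda(m_j)=0$, and the entries of $\lambda$ are distinct with sum $-1$. Comparing first cofactors gives $\det(m_1,m_2,m_3,v)=\pm2\lambda(v)$, so $\det(m_1,m_2,m_3,2b)=\pm d$. Thus $m_1,m_2,m_3,2b$ is a basis of the lattice of integer vectors with sum divisible by $d$. Every $a\in A$ can be written with integer coefficients as
\[
a=2tb-\kappa_1m_1-\kappa_2m_2-\kappa_3m_3,\qquad \kappa_1+\kappa_2+\kappa_3=2t-1.
\]
Here $\lambda(a)=-(2q-1)t$ and $k_j(a)=-\kappa_j$. We must show that $t=0$ gives only the $m_j$, and that $t\geq1$ forces every $\kappa_j\geq1$. So let $t\geq0$. After eliminating $\kappa_1$, the inequalities $a_i\geq0$ read
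\begin{align}
t+\kappa_2-2\kappa_3&\leq q,\label{eq:1}\\
(2q+1)\kappa_2+(2q-1)\kappa_3&\geq(4q-3)t-(3q-2),\label{eq:2}\\
2q\kappa_2+\kappa_3&\leq(2q-1)t,\label{eq:3}\\
2q\kappa_3&\leq(2q-1)t.\label{eq:4}
\end{align}

Suppose $\kappa_3=-s<0$. Then \eqref{eq:3} gives $(2q+1)\kappa_2<2qt+2s$, so \eqref{eq:2} gives $(2q-3)(t+s)<3q-2$. Either $t+s=1$, or $q=3$ and $t+s=2$. In the first case \eqref{eq:2} and \eqref{eq:3} force $\kappa_2=0$, so $a=m_3$. In the second, \eqref{eq:2} gives $\kappa_2\geq1$, contradicting \eqref{eq:1}.

Suppose $\kappa_3\geq0$. If $t=0$, then $\kappa_3=0$ and $\kappa_2\in\{0,-1\}$, so $a$ is $m_1$ or $m_2$. If $t\geq1$, then $\kappa_2,\kappa_3\leq t-1$ by \eqref{eq:3} and \eqref{eq:4}, so $\kappa_1\geq1$. If $\kappa_2$ or $\kappa_3$ were nonpositive, the left side of \eqref{eq:2} would be at most $(2q+1)(t-1)$, which is too small. So $\lambda$ is a flipping wall.

Any two of the last three entries of $\lambda$ have negative sum. Two permutations of $\lambda$ are therefore both negative on $(x_ix_j)^{d/2}$, where $i\neq j$ avoid the positions of their largest entries. By Lemma \ref{lem:cross}, $S_4\lambda$ is admissible.
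\end{proof}

\section{Classification of the cases with a unique compactification}\label{sec:classification}

Let $U$ be any modular compactification. Our plan is to show first that $U$ contains the Fermat form, and then to move inside the fixed spaces of its symmetry groups until we reach forms with large stabilizers. These supply enough ties to determine $U$.

Call a weight $f$ \emph{symmetric} if $-f\in S_Nf$. Such a weight is a tie as soon as $U$ meets $V_{f\geq0}$. We say that $F$ \emph{degenerates} to $F'$ if $F'$ is reached from $F$ by changes of coordinates and steps $F\mapsto F_f$, where $F\in V_{f\geq0}$ and $f$ is symmetric or a tie. By Proposition \ref{prop:tie}, $U$ is closed under degeneration. A \emph{cone}, meaning a form that omits a variable $x_j$, degenerates to $0$ by the weights $e_i-e_j$. So $U$ contains no cones.

\begin{proposition}\label{prop:smooth}
Every smooth form lies in $U$.
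\end{proposition}
\begin{proof}
Suppose $F\notin U$ is smooth, and choose an arc through $F$ with generic point in $U$. After base change, a second model of this arc has its limit in $U$. Apply the Cartan decomposition to the matrix relating the two models. We obtain a weight $f\neq0$, which we may take to be decreasing, such that $F\in GV_{f\geq0}$ and $U$ contains some $F'\in V_{f\leq0}$.

By Lemma \ref{lem:smooth}, the entries of $f+f^*$ are nonnegative and not all zero. The symmetric weight $f^*-f=(f+f^*)-2f$ is nonnegative on the monomials of $F'$, and it vanishes on one only if $f+f^*$ does. So $F'$ degenerates to a cone, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $\Gamma\subset\SL_N$ be reductive with centralizer $L\subseteq G$, and suppose that $\emptyset\neq U^\Gamma\subseteq V^{ss}$. Then every polystable $F\in V^\Gamma$ lies in $\overline{LF'}$ for some $F'\in U^\Gamma$. In particular, $F\in U$ if $LF$ has maximal dimension among the $L$-orbits in $V^\Gamma$.
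\end{lemma}
\begin{proof}
Theorem \ref{thm:luna}, applied over \'etale affine charts of $U\git G$, shows that $U^\Gamma\git L$ is finite over $U\git G$, hence proper. So the dominant map $U^\Gamma\git L\to(V^{ss})^\Gamma\git L$ is surjective. By Luna's criterion, $LF$ is the closed orbit in its fiber.
\end{proof}

\begin{corollary}\label{cor:tools}\leavevmode
\begin{enumerate}
\item If a finite irreducible group $\Gamma\subset\SL_N$ fixes $\sum x_i^d$, then $V^\Gamma-\{0\}\subseteq U$.
\item Suppose $U\subseteq V^{ss}$, and $U$ meets $V^S$ for every diagonal torus $S\subset\SL_N$ that fixes a polystable form. Then $U=V^{ss}$.
\item If every form degenerates to $0$ or to a polystable form, then $U=V^{ss}$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1), $L$ is the group of scalars, so every nonzero fixed form is polystable. Apply Proposition \ref{prop:smooth} and Lemma \ref{lem:fixed}.

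In (2) and (3) we have $U\subseteq V^{ss}$, and by openness it suffices to show that $U$ contains each polystable $F$. For (2), let $\Gamma=S$ be a maximal torus of the stabilizer of $F$, which is reductive. Then $LF$ has the maximal dimension $\dim L-\dim S$. For (3), take $\Gamma$ trivial. Some $F'\in U$ has $F$ in its orbit closure, and a polystable degeneration of $F'$ must lie in $GF$.
\end{proof}

\begin{proposition}\label{prop:divisible}
If $N\mid d$, then $U=V^{ss}$.
\end{proposition}
\begin{proof}
Let $\Gamma$ be generated by the even permutations and the diagonal matrices in $\SL_N$ of order dividing $d$. By Corollary \ref{cor:tools}(1), $(x_1\cdots x_N)^{d/N}\in U$. So every weight with $f(b)=0$ is a tie, and every unstable form degenerates to $0$. Thus $U\subseteq V^{ss}$, and Corollary \ref{cor:tools}(2) applies.
\end{proof}

\subsection{Plane quartics and cubics of small dimension}
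We use the following known descriptions of stability.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item \cite[Chapter 4, \S2]{MFK} A plane quartic is stable if it has only nodes and ordinary cusps. A cubic surface is stable if it has only $A_1$ singularities.
\item \cite[Theorem 1.1]{Al} A cubic threefold is stable if it has only singularities of types $A_1,\ldots,A_4$.
\item \cite[Section 2]{La} A cubic fourfold that is not stable lies in $GV_{f\geq0}$, where $f$ or $-f$ is one of
\begin{gather*}
(1,0,0,0,0,-1),\quad(2,0,0,0,-1,-1),\quad(1,1,1,1,-2,-2),\\
(4,1,1,-2,-2,-2),\quad(2,1,0,0,-1,-2).
\end{gather*}
\end{enumerate}
\end{theorem}

We write $p_i$ for the $i$th coordinate point. Call a singular point \emph{thin} if the quadratic term of the local equation has rank at most $2$.

\begin{lemma}\label{lem:thin}
A cubic form in $3\leq N\leq6$ variables with a thin point degenerates to $0$ or to a polystable form.
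\end{lemma}
\begin{proof}
With the thin point at $p_N$, write $F=x_Nx_1\ell+F'$, where $\ell$ and $F'$ omit $x_N$. The weight $e_1-e_N$ removes $x_1$ from $\ell$ and $F'$. Then either $F$ is a cone or we may take $\ell=x_2$. The weight $e_2-e_1$ leaves
\[
x_1x_2x_N+F''(x_3,\ldots,x_{N-1}).
\]
For $N=3$ this is $x_1x_2x_3$. If $F''$ is smooth, the form is polystable by Lemma \ref{lem:smooth} and Luna's criterion for the diagonal torus of $\SL_3$ acting on $x_1,x_2,x_N$.

Suppose $F''$ is not smooth. For $N=4$ it is zero. For $N=5$ it has a double root and is removed by a weight $e_3-e_4$. For $N=6$ it has a thin point, and the same steps turn it into a cone or $x_3x_4x_5$. We end with a cone or with the polystable form $x_1x_2x_6+x_3x_4x_5$.
\end{proof}

\begin{proposition}\label{prop:sporadic}
If $(N,d)$ is $(3,4)$, $(4,3)$, $(5,3)$ or $(6,3)$, then $U=V^{ss}$.
\end{proposition}
\begin{proof}
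We verify the hypothesis of Corollary \ref{cor:tools}(3) for a form $F$ that is not stable.

\emph{Plane quartics.} Here $F$ has a point of multiplicity at least $3$ or a double point worse than a cusp. So we may assume $F\in V_{f\geq0}$ for $f=(1,0,-1)$, and then
\[
F_f=\alpha x_1^2x_3^2+\beta x_1x_2^2x_3+\gamma x_2^4.
\]
If $\alpha=0$, the weight $e_2-e_1$ takes this to $0$. If $\beta=\gamma=0$, it is a cone. Otherwise it is polystable.

\emph{Cubic surfaces.} Here $F$ has a thin point, and Lemma \ref{lem:thin} applies.

\emph{Cubic threefolds.} We may assume that $p_5$ is a singular point of corank one and not of type $A_2$, $A_3$ or $A_4$. Since it is not $A_2$,
\[
F=x_5q+x_4^2\ell+x_4q'+c,
\]
where $q,\ell,q',c$ are forms in $x_1,x_2,x_3$ and $q$ is nondegenerate. Since it is not $A_3$, either $\ell=0$ or $\ell$ is tangent to the conic $q=0$. In the second case $q'$ vanishes at the point of tangency, since the singularity is not $A_4$. In both cases we can arrange that $q=x_1x_3+x_2^2$, that $\ell=\alpha x_1$, and that $q'$ omits $x_3^2$. The weight $(2,1,0,-1,-2)$ then gives the limit
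\[
x_1x_3x_5+x_2^2x_5+\alpha x_1x_4^2+\beta x_2x_3x_4+\gamma x_3^3.
\]
If $\alpha=0$ then $p_1$ is thin, and if $\beta=\gamma=0$ then $p_3$ is thin. Otherwise the limit is polystable.

\emph{Cubic fourfolds.} The form $x_1x_2x_3+x_4x_5x_6$ lies in $U$. This follows from Corollary \ref{cor:tools}(1), applied to the group generated by the even permutations and the diagonal matrices of order $3$ that fix it. So a weight is a tie whenever its entries split into two triples with sum zero. This includes all the weights in Theorem \ref{thm:known}(3), so we may assume that $F\in V_{f=0}$ for one of them. For the first two, $p_1$ is thin. We treat the other three in turn.

For $f=(1,1,1,1,-2,-2)$ we have $F=x_5q+x_6q'$, with $q,q'$ quadrics on $\PP^3$. If they meet transversally, the pencil is stable for $\SL_2\times\SL_4$, and $F$ is polystable by Luna's criterion. Otherwise a point where they fail to be transverse is a thin point of $F$.

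For $f=(4,1,1,-2,-2,-2)$ we have $F=x_1q(x_4,x_5,x_6)+\phi$, with $\phi$ linear in $x_4,x_5,x_6$ and quadratic in $x_2,x_3$. Either $p_1$ is thin or $q$ is nondegenerate; assume the latter. All one-parameter subgroups of $\SL_2\times\SO(q)$ are symmetric, so we may assume that $\phi$ has a closed orbit under this group. The action is that of $\SO_3\times\SO_3$ on $3\times3$ matrices, so we may take $\phi$ diagonal in orthonormal bases. If $\phi$ has rank at most $1$, then $F$ has a thin point on the line $p_2p_3$.

Suppose instead that $\phi$ has rank at least $2$. The $\SL_2\times\SL_3$-orbit of $(q,\phi)$ is closed, and the connected center of the centralizer of $f$ in $\SL_6$ acts by $(q,\phi)\mapsto(tq,t^{-1}\phi)$. The invariant $\det q$ has weight $3$ and is nonzero. The invariants $\det\phi$ and $(q\otimes\mathrm{disc})(\wedge^2\phi)$ have weight $-3$. The first is nonzero in rank $3$ and the second in rank $2$. So the orbit under the centralizer is closed, and $F$ is polystable.

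For $f=(2,1,0,0,-1,-2)$ we have
\[
F=x_1x_6\ell+x_2x_5\ell'+\alpha x_2^2x_6+\beta x_1x_5^2+c,
\]
with $\ell,\ell',c$ forms in $x_3,x_4$. Either $p_1$ or $p_6$ is thin, or $\alpha\beta\ell\neq0$; assume the latter. Suppose $F$ is not polystable. By Luna's criterion, after a linear change of $x_3,x_4$ we have $F\in V_{\mu\geq0}$, where $\sum\mu_i=0$, $\mu_3\geq\mu_4$, and $\mu$ is not a multiple of $f$. Put $s=\mu_1+\mu_6$. Adding the weights of the $\alpha$ and $\beta$ terms gives $s\leq-2(\mu_3+\mu_4)$.
\begin{itemize}
\item Suppose $\ell$ is a multiple of $x_3$, as we may arrange if $\mu_3=\mu_4$. Then $s\geq-\mu_3$, so $\mu_3+2\mu_4\leq0$. If $c$ involved $x_4^3$, we would get $\mu_3=\mu_4=0$ and equality throughout, making $\mu$ a multiple of $f$. So $x_3\mid c$, and $F$ has a limit under $(-2,1,4,-2,1,-2)$.
\item Otherwise $\mu_3>\mu_4$ and $s\geq-\mu_4$. Then $2\mu_3+\mu_4\leq0$ and $\mu_2+\mu_5\leq-\mu_3$. So $x_3^2\mid c$ and $x_3\mid\ell'$, and $F$ has a limit under $(2,-1,2,-4,-1,2)$.
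\end{itemize}
Either limit puts us in the previous case.
\end{proof}

\subsection{Sextic surfaces}

\begin{proposition}\label{prop:sextic}
If $(N,d)=(4,6)$, then $U=V^{ss}$.
\end{proposition}
\begin{proof}
Use the coordinates
\[
\tfrac12(a_1+a_2-a_3-a_4,\ a_1-a_2+a_3-a_4,\ a_1-a_2-a_3+a_4)
\]
on $A$. Then $b=0$, and $S_4$ acts by permutations and even sign changes. Up to scaling and the action of $S_4$, the points of $A$ are the \emph{inner} vectors $(1,0,0)$, $(2,1,0)$, $\pm(1,1,1)$ and the \emph{outer} vectors $(3,1,1)$, $(3,2,2)$, $(2,2,1)$. The negative of an outer vector is not in $A$.

\emph{Step 1: for each primitive inner vector $u$, some form in $U$ has support $\{u,-u\}$.} For $u=(1,0,0)$, take $F_1=x_1x_2x_3x_4(x_1x_2+x_3x_4)$. It lies in $U$ by Corollary \ref{cor:tools}(1), applied to the group generated by the Klein four-group and the matrices $\mathrm{diag}(\zeta,\zeta^{-1},\eta,\eta^{-1})$ with $\zeta^6=\eta^6=1$.

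Next let $\Gamma$ be the torus with weight $(1,-1,1,-1)$, which fixes $F_1$. The one-parameter subgroups of the group $\SL_2\times\SL_2$ in its centralizer are symmetric. So every form in $V^\Gamma$ degenerates to $0$ or to a polystable form. By Lemma \ref{lem:fixed}, $U$ contains all polystable forms in $V^\Gamma$. One of them is $x_1^3x_2^2x_4+x_2x_3^3x_4^2$, with support $\pm(2,0,1)$.

Finally let $\Gamma$ be generated by the cyclic permutations of $x_2,x_3,x_4$ and the diagonal matrices in $\SL_4$ that fix $x_1$ and have order dividing $6$. Then
\[
V^\Gamma=\langle x_1^6,\ x_1^3x_2x_3x_4,\ (x_2x_3x_4)^2,\ x_2^6+x_3^6+x_4^6\rangle,\qquad L=\mathbb{G}_m^2.
\]
An unstable form in $V^\Gamma$ is a cone or is divisible by $x_1^3$, and in the second case $e_1-e_2$ takes it to $0$. Since $V^\Gamma$ contains the Fermat form, Lemma \ref{lem:fixed} gives $x_1^3x_2x_3x_4+(x_2x_3x_4)^2\in U$. This form has support $\pm(1,1,1)$.

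Consequently every $f\in\Q^3$ orthogonal to an inner vector is a tie.

\emph{Step 2: $U\subseteq V^{ss}$.} Otherwise, choose a form in $U$ whose support $\Sigma$ lies in an open half-space and is as small as possible. Let $C$ be the cone of linear functions that are nonnegative on $\Sigma$. By minimality, every tie in $C$ vanishes on $\Sigma$.

The set $\Sigma$ spans $\R^3$, since otherwise a function positive on $\Sigma$ could be adjusted to vanish on an inner vector outside its span. So no nonzero element of $C$ is orthogonal to an inner vector. Therefore $C$ is cut out by outer vectors, and we may assume that $C-\{0\}$ lies in the open positive or negative orthant. Put $\phi_i=|f_i|/(|f_1|+|f_2|+|f_3|)$. Each defining inequality of $C$ compares some $\phi_i$ with one of the six quantities
\[
\tfrac14,\qquad\tfrac25,\qquad\phi_j+\tfrac12\phi_k,\qquad\tfrac23,\qquad\tfrac32\phi_j+\phi_k,\qquad3\phi_j+\phi_k,
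\]
where $\{i,j,k\}=\{1,2,3\}$. They are lower bounds for $\phi_i$ in the positive orthant and upper bounds in the negative one. The points $P=(\frac12,\frac14,\frac14)$ and $P'=(\frac25,\frac25,\frac15)$ are orthogonal to inner vectors. We get a contradiction by showing that a permutation of one of them satisfies all the inequalities.

In the positive orthant, every index has a lower bound, since otherwise we could decrease $f_i$ to $0$. Each bound implies $\phi_i\geq\frac14$. The last three imply $\phi_i>\frac12$, so they do not occur. The second and third imply $\phi_i\geq\frac25$, so they occur for at most one index, say $i=1$. Then $P$ satisfies all the inequalities.

In the negative orthant, $P$ satisfies all six bounds for $i=2,3$ and the last three for $i=1$. So we may assume that every index has one of the first three bounds. Then two indices cannot both have the bound $\frac14$, as the remaining coordinate would be at least $\frac12$. Say that $1$ and $2$ do not have it. Then $P'$ satisfies all the inequalities.

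\emph{Step 3.} Let $S\subset\SL_4$ be a nontrivial diagonal torus fixing a polystable form. The Newton polytope of this form has dimension at most $2$ and contains $b$, so it has a unimodular triangulation. Since $2b$ is integral and $b$ is not, $b$ is the midpoint of an edge $[u,-u]$ of the triangulation. The vector $u$ is inner, so $U$ meets $V^S$ by Step 1. Corollary \ref{cor:tools}(2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Uniqueness in the listed cases follows from Propositions \ref{prop:divisible}, \ref{prop:sporadic} and \ref{prop:sextic}. In every other case we have found a nonempty admissible set. For $N=3$ use Examples \ref{ex:quintic} and \ref{ex:septic} and Proposition \ref{prop:plane}. For $d=3$ use Proposition \ref{prop:cubic}. For $N,d\geq4$ use Propositions \ref{prop:general} and \ref{prop:surface}. Theorem \ref{thm:construction} then gives an exotic compactification.
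\end{proof}

\section{Compactifications by unstable hypersurfaces in large degree}

\begin{theorem}\label{thm:count}
For each $N\geq3$ there is a $c>0$ with the following property. If $d$ is large and $N\nmid d$, then at least $2^{\,c\,d^{(N-1)(N-2)/2}}$ modular compactifications contain unstable forms.
\end{theorem}

We look for walls close to the slice $a_N=d/N$. Fix a nonzero class of $d$ modulo $N$, and put $n=N-1$. Let $E=\{v\in\R^N:\sum v_i=0\}$ and $Q=E\cap\Z^N$. The points of $A-b$ lie in a single coset $\omega+Q$, which depends only on the class of $d$, and
\[
A-b=\{v\in\omega+Q: v_i\geq-d/N\text{ for all }i\}.
\]
Let $M=Q+\Z\omega$. Then $M/Q$ is cyclic of order $e=N/\gcd(N,d)\geq2$. For $1\leq j\leq n$, let $z_j\in E$ have last coordinate $0$ and $i$th coordinate $(n\delta_{ij}-1)/N$ for $i\leq n$.

Given $\rho<1$ and $\eta>0$, call a basis $u_1,\ldots,u_n$ of $M$ \emph{adapted} if $u_j\in\omega+Q$ and $|u_j/d-\rho z_j|<\eta$ for all $j$.

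\begin{lemma}\label{lem:adapted}
Choose $\rho$ close to $1$, then $\eta$ small, then $d$ large. For every adapted basis there is a flipping wall $\lambda$ with $A_\lambda=\{b+u_1,\ldots,b+u_n\}$. These walls lie in the union of two admissible sets of flipping walls.
\end{lemma}
\begin{proof}
Each $b+u_j$ lies in $A$ and has positive entries. Let $k_1,\ldots,k_n$ be the coordinates for the basis, put $\ell=\sum k_j$, and define $\lambda(a)=\ell(a-b)-1$.

Let $v\in A-b$ have $\ell(v)=-m\leq1$. Then $e$ divides $m+1$. The inequality $v_i\geq-d/N$ gives
\[
-k_i\leq\frac{m+1/\rho}{n}+O(\eta\|k\|_1).
\]
Since $\|k\|_1=-m+2\sum\max(-k_i,0)$, it follows that $\|k\|_1=O(m+2)$. The constants depend only on $N$. So for suitable $\rho$ and $\eta$,
\[
-k_i\leq\frac{m+1}{n}+\frac{m+2}{4n^2}\qquad(1\leq i\leq n).
\]
If $m=-1$, then all $k_i\geq0$, so $v$ is one of the $u_j$. Otherwise $m\geq1$. Suppose some $k_j\geq0$. Summing the other $n-1$ inequalities gives $3m\leq4n+2$, so the last term above is less than $1/n$. Hence $-k_i\leq t$ for all $i$, where $t=\lfloor(m+1)/n\rfloor$, and
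\[
nt-1\leq m\leq(n-1)t.
\]
This forces $t=1$ and $m+1=n$. Then $e$ divides both $n$ and $N$, which is impossible. With Lemma \ref{lem:distinct}, this shows that $\lambda$ is a flipping wall.

The function $\ell$ is nonzero and integral on $M$, and $\ell(u_j/d)=1/d$. So its direction is close to that of $v\mapsto v_N$ or $v\mapsto-v_N$. Sort the walls by this sign. Consider permutations of two walls of the same sign, and choose $i\neq j$ so that the last coordinate of each is moved into $\{i,j\}$. For the sign $+$, both are negative on $x_k^d$ with $k\neq i,j$. For the sign $-$, both are negative on $x_i^{\lfloor d/2\rfloor}x_j^{\lceil d/2\rceil}$. Now apply Lemma \ref{lem:cross}.
\end{proof}

\begin{lemma}\label{lem:many}
For fixed $\rho$ and $\eta$ there is a $c'>0$ such that, for large $d$, there are at least $c'd^{n(n-1)/2}$ adapted bases.
\end{lemma}
\begin{proof}
Regard a basis as an isomorphism $\Z^n\to M$. There is a basis $\psi_0$ contained in $\omega+Q$. Indeed, lift the character $M\to M/Q=\Z/e$, $\omega\mapsto1$, to a primitive linear function on $M$, and choose a basis on which that function equals $1$.

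The map $\psi_\infty:\R^n\to E$, $e_j\mapsto\rho z_j$, has rank $n-1$. Choose a rational full flag $\Phi$ in $\R^n$ with $\Phi_1=\ker\psi_\infty$, and let $\Psi$ be the flag $\Psi_i=\psi_\infty(\Phi_{i+1})$ in $E$. Let $\nu$ be a regular unipotent automorphism of $M$ that fixes $\Psi$ and is congruent to $1$ modulo $e$. Every flag converges to $\Psi$ under the powers of $\nu$. So for large $r$, the basis $\psi_1=\nu^r\psi_0$ satisfies $\psi_1\Phi=\tau\Psi$ with $\tau\in\GL(E)$ as close to $1$ as we like. Fix $r$ and $\tau$ so that $\tau\psi_\infty$ is within $\eta/2$ of $\psi_\infty$.

Let $\mathfrak n$ be the space of matrices $B$ with $B\Phi_{i+1}\subseteq\Phi_i$ for all $i\geq0$. It is a rational subspace of dimension $n(n-1)/2$, and it contains $B_0=\psi_1^{-1}\tau\psi_\infty$. For every $B\in\mathfrak n$ with entries in $e\Z$, the map $\psi_1(1+B)$ is a basis contained in $\omega+Q$. It is adapted when $d$ is large and $B/d$ lies in a fixed small neighborhood of $B_0$.
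\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
An $S_N$-orbit of walls comes from at most $N!\,n!$ bases. By Lemmas \ref{lem:adapted} and \ref{lem:many}, there is an admissible set $\Lambda_0$ of flipping walls with at least $c''d^{n(n-1)/2}$ orbits, for some $c''>0$. Each nonempty union $\Lambda$ of these orbits is admissible, so $U_\Lambda$ is a modular compactification containing unstable forms. For $\lambda\in\Lambda_0$, the set $U_\Lambda$ meets $V_{\lambda\geq0}$ if and only if $\lambda\in\Lambda$, by Theorem \ref{thm:construction} and Lemma \ref{lem:tests}. So the $U_\Lambda$ are all distinct.
\end{proof}

\end{document}
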